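\documentclass{amsart}
\usepackage{amsmath,amssymb,mathtools,a4wide}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\id}{\mathrm{id}}

\title[Edge dislocations as ground states]{Edge dislocations as ground states of a particle system: existence, classification, and the semi-discrete energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study particles in the plane that interact through a short-range pair potential favouring the triangular lattice. There is no reference lattice, slip system or core radius, and particles may be moved, added or removed. We prove that edge dislocations exist in this model as infinite ground states. Apart from the perfect lattice, they are the only nonempty ground states with finitely many defects, and the only ones with at most logarithmic energy. Each has a Burgers vector of minimal length, a bounded core, Volterra's far field, and the same core energy. We also show that the minimizers for a large clamped crystal contain exactly the least possible number of such cores, and we expand the minimal energy up to a vanishing error. The expansion is that of semi-discrete dislocation theory, which is thereby derived from an interatomic potential.
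\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Since Volterra \cite{V07}, a line defect has been described by cutting an elastic body and closing the cut after a rigid motion. A translation gives a dislocation and a rotation gives a disclination. In a cross-section the defect is a point, at which the elastic energy of an edge dislocation diverges logarithmically. Semi-discrete theories remove the divergence by treating a small disc, the core, separately. Cermelli and Leoni \cite{CL} expanded the energy in the core radius and identified its finite part, the renormalized energy. Cesana, De Luca and Morandotti \cite{CDM} recovered this expansion from dipoles of wedge disclinations, giving an energetic form to a construction of Eshelby \cite{Esh}. For $\Gamma$-convergence results in linear and nonlinear elasticity we refer to \cite{GLP,DGP,Gin,SZ,MSZ}, and for grain boundaries to \cite{LL,FGS}.

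These theories assume that the atoms confine their disorder to cores of atomic size, that linear elasticity holds elsewhere, and that each core contributes a fixed energy. We ask whether an interatomic potential actually produces this behaviour.

Most rigorous work on the question uses a fixed reference lattice, as in \cite{AO}. For screw dislocations the displacement is a scalar. In that setting Ponsiglione \cite{Pon} found the leading term of the energy, and Alicandro, De Luca, Garroni and Ponsiglione \cite{ADGP} the next one. Hudson and Ortner \cite{HO} proved that a stable screw dislocation exists in an infinite lattice under anti-plane deformations. For edge dislocations, the leading term is derived in \cite{ADLPP,ADPP} from lattice models with slip variables. Ehrlacher, Ortner and Shapeev \cite{EOS} analyse the far field of an atomistic dislocation in great generality, but its existence is an assumption there. A mesoscopic model without a reference lattice is proposed in \cite{LM}. On the other side, crystallization theorems \cite{HR,Rad,Theil,AFS,DF} start from free particles, but they concern crystals without dislocations. To our knowledge, it was not known for any pair potential in the plane that an edge dislocation exists as a ground state.

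\medskip
\noindent\textbf{Main contributions.}
We take a pair potential $V$ with a hard core and one narrow well, with minimum $V(1)=-1$. A particle $x$ of a configuration $X\subset\R^2$ has the excess energy
\[
e(x)=3+\frac12\sum_{y\in X\setminus\{x\}}V(|x-y|).
\]
This is nonnegative and vanishes on the unit triangular lattice $\Lambda$. We call $X$ a ground state if no change inside a bounded set lowers $\sum e(x)$, even if it alters the number of particles. Where $e$ is small, $X$ is a distorted copy of $\Lambda$, described by a multivalued map $\psi$ from the physical plane to the plane of $\Lambda$.

Our first result (Theorem~\ref{t:exist}) is that there is a ground state for which, outside a ball,
\begin{equation}\label{e:far}
\psi(x)=x+u_b(x)+v(x),\qquad b\in\Lambda,\quad |b|=1,\quad \nabla v\in L^2 .
\end{equation}
Here $u_b$ is Volterra's displacement with Burgers vector $b$. Thus a potential whose state of least energy is a perfect crystal also has non-periodic ground states, and these are the edge dislocations of elasticity theory.

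Our second result (Theorem~\ref{t:class}) is a converse. If a nonempty ground state has finitely many defects, or if its energy grows at most logarithmically, then it is a perfect lattice or, after a rigid motion, of the form \eqref{e:far}. In the latter case
\[
\sum_{x\in X,\ |x|<r}e(x)=\kappa\log r+\gamma+o(1),\qquad \kappa=\frac{V''(1)}{4\sqrt3\,\pi},
\]
and the core energy $\gamma$ depends only on $V$. In particular, no vacancy, isolated disclination, or dislocation with a longer Burgers vector is a ground state.

Our third result (Theorem~\ref{t:clamped}) concerns a crystal that fills a large domain $R\Omega$ and is clamped outside it with total Burgers vector $b$. Let $M$ be the least number of unit lattice vectors with sum $b$. Then every minimizer has exactly $M$ cores of bounded size, and the minimal energy is
\begin{equation}\label{e:expansion}
M(\kappa\log R+\gamma)+\min\W+o(1)\qquad\text{as }R\to\infty .
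\end{equation}
Here $\W$ is the renormalized energy of linear elasticity, and the rescaled cores converge to its minimizers. This is the expansion of \cite{CL,CDM}, with a clamped boundary in place of a traction-free one, and with the core energy determined by $V$. The number, size and separation of the defects are all conclusions. The last two results are analogous to the classification of locally minimizing Ginzburg--Landau vortices \cite{Sha,San2} and to the theorem of Bethuel, Brezis and H\'elein \cite{BBH}.

\medskip
\noindent\textbf{Outline of the paper and methods.}
Section~\ref{s:model} introduces the model. Section~\ref{s:annuli} contains a sharp lower bound on annuli without defects and a method for gluing configurations.

The main step is in Section~\ref{s:defects}. The ball construction of Jerrard and Sandier \cite{Jer,San1} does not directly give the precision we need. In elasticity it loses a constant at each merging of balls, there may be of order $\log R$ defects, and their energy may be too small to pay for these losses. We use minimality instead, and show that \emph{every} defect of a minimizer carries almost the energy of one dislocation at every scale. Indeed, a thick annulus around a defect either contains another defect, or has nontrivial holonomy, or can be filled with perfect crystal. In each case the energy must grow. The argument is in the spirit of the density bound of De Giorgi, Carriero and Leaci \cite{DCL}, and it uses Widman's hole filling \cite{Wid}. It leaves only boundedly many clusters of defects, to which a ball construction applies.

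In Section~\ref{s:ground} we classify ground states, and in Section~\ref{s:finite} we prove existence and \eqref{e:expansion}. Apart from classical linear elasticity, the only external tool is the rigidity estimate of Friesecke, James and M\"uller \cite{FJM}.

\medskip
\textsc{Notation.}
We write $B_r(x)$ for open balls, $A_{r,r'}(x)\coloneqq B_{r'}(x)\setminus\overline B_r(x)$, and $A_t(x)\coloneqq A_{t,2t}(x)$. The centre is omitted when it is the origin. The open $2$-neighbourhood of a set $U$ is $U^+$. The positive constants $c,C$ may change from line to line. Unless otherwise stated, they depend only on $V$ and on the data of the clamped problem.

\section{The mechanical model}\label{s:model}

\subsection{Particles and ground states}
Fix $r_-<1<r_+$ with $r_->2\sin(\pi/7)\,r_+$. Let $V\colon(0,\infty)\to\R\cup\{+\infty\}$ satisfy the following conditions.
\begin{itemize}
\item[(V1)] $V=+\infty$ on $(0,r_-)$ and $V=0$ on $[r_+,\infty)$. Moreover, $V$ is finite on $(r_-,\infty)$ and continuous from $[r_-,\infty)$ to $\R\cup\{+\infty\}$.
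\item[(V2)] $V(1)=-1$ and $V>-1$ elsewhere, $V$ is of class $C^3$ near $1$, and $V''(1)>0$.
\end{itemize}
These are narrow-well potentials of the kind considered in \cite{AFS}.

A \emph{configuration} is a set $X\subset\R^2$ with $V(|x-y|)<\infty$ for all distinct $x,y\in X$. Two particles are \emph{neighbours} if their distance is less than $r_+$. Two neighbours of $x$ that subtend an angle at most $2\pi/7$ would be closer than $r_-$. So the number $n(x)$ of neighbours of $x$ is at most six, and
\[
e(x)=\frac{6-n(x)}2+\frac12\sum_{y\text{ neighbour of }x}\big(V(|x-y|)+1\big)\ge0 .
\]
We set $\E(X;U)\coloneqq\sum_{x\in X\cap U}e(x)$.

\begin{definition}
A configuration $X$ is a \emph{ground state} if $\E(X;B_r)\le\E(X';B_r)$ for every $r>2$ and every configuration $X'$ that coincides with $X$ outside $B_{r-2}$.
\end{definition}

If $V$ is differentiable on $(r_-,\infty)$ and $V(r_-)=+\infty$, then the forces on each particle of a ground state balance.

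\subsection{Crystalline regions and the Burgers vector}
Fix a small $\eta>0$, depending only on $V$. A \emph{defect} is a particle with $e(x)\ge\eta$. A \emph{cell} is a triangle of mutually neighbouring particles.

Suppose that neither $x$ nor any of its neighbours is a defect. Then $x$ has six neighbours at distance $1+O(\sqrt\eta)$, and their mutual distances are at least $1-C\sqrt\eta$. The six angles at $x$ are thus at least $\pi/3-C\sqrt\eta$. As they add up to $2\pi$, they all equal $\pi/3+O(\sqrt\eta)$. Hence $x$ is surrounded by six almost equilateral cells. Two such cells cannot overlap, because of the hard core.

Let $U$ be open, connected, and at distance more than $5$ from all defects. The part of $U$ covered by cells is open and closed in $U$. So either $U$ contains no particle, or $U$ is tiled by cells. In the second case we call $U$ \emph{crystalline}.

On a crystalline set we map one cell affinely onto a triangle of $\Lambda$, preserving the orientation, and continue across the edges. This gives the multivalued, piecewise affine \emph{developing map} $\psi$. It is unique up to composition with maps $z\mapsto\zeta z+b$, where $b\in\Lambda$ and $\zeta$ is a rotation by a multiple of $\pi/3$. Continuation along a counterclockwise loop composes $\psi$ with such a map, the \emph{holonomy} of the loop. If $\zeta=I$, we call $b$ the \emph{Burgers vector}.

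Let $\|b\|$ be the least number of unit vectors of $\Lambda$ with sum $b$. We can write $b=pa+qa'$ with adjacent unit vectors $a,a'$ and integers $p,q\ge0$. Then $\|b\|=p+q$ and $|b|^2=p^2+pq+q^2$. Hence $|b|^2$ is an integer and
\begin{equation}\label{e:norm}
|b|^2\ge\|b\|,\qquad\text{with equality if and only if }\|b\|\le1 .
\end{equation}

The \emph{strain} is the symmetric matrix $\epsilon$ in the polar decomposition $\nabla\psi=(I+\epsilon)P$, $P\in SO(2)$. It satisfies $|\epsilon|=\operatorname{dist}(\nabla\psi,SO(2))\le C\sqrt\eta$ and
\begin{equation}\label{e:lin}
|\epsilon-\sym(\nabla\psi-I)|\le|\nabla\psi-I|^2 .
\end{equation}
On adjacent cells, the values of $\nabla\psi$ differ by at most $C$ times the larger strain.

Let $a_1,a_2,a_3$ be the three unit directions of $\Lambda$. For crystalline $U$ we set
\[
\I(U)\coloneqq\int_UW(\nabla\psi)\ud x,\qquad
W(G)\coloneqq\frac{2\det G}{\sqrt3}\sum_{i=1}^3\big(V(|G^{-1}a_i|)+1\big).
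\]
The integral over a cell is half the sum of $V+1$ over its sides. Therefore
\begin{equation}\label{e:EI}
\I(U)\le\E(X;U^+),\qquad\text{and}\qquad \E(X;U)\le\I(U^+)\quad\text{if $U^+$ is crystalline.}
\end{equation}

\subsection{Linear elasticity and the clamped problem}
Taylor expansion gives $W(\nabla\psi)=Q(\epsilon)+O(|\epsilon|^3)$, where
\[
Q(S)\coloneqq\frac{V''(1)}{\sqrt3}\sum_{i=1}^3(a_i\cdot Sa_i)^2=\frac12\,\C S:S .
\]
Here $\C$ is the isotropic elasticity tensor with Lam\'e constants $\lambda=\mu=\sqrt3\,V''(1)/4$. Since $\eta$ is small, $W(\nabla\psi)$ is comparable to $|\epsilon|^2$. For every symmetric $S$ we have $|\epsilon|^3\le8|S|^3+4|\epsilon||\epsilon-S|^2$, and so
\begin{equation}\label{e:convex}
W(\nabla\psi)\ge Q(S)+\C S:(\epsilon-S)+c|\epsilon-S|^2-C|S|^3 .
\end{equation}

We recall the properties of Volterra's displacement $u_b$; see \cite{HL,CL}. It is multivalued, with increment $b$ around the origin. Its gradient $\beta_b$ is real analytic away from the origin, homogeneous of degree $-1$, and linear in $b$. We put $\epsilon_b\coloneqq\sym\beta_b$ and $\sigma_b\coloneqq\C\epsilon_b$. The stress $\sigma_b$ is divergence free and has zero resultant on circles around the origin. Moreover,
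\[
\int_{A_{r,r'}}Q(\beta_b)\ud x=\kappa|b|^2\log\frac{r'}r,\qquad
\kappa=\frac{\mu(\lambda+\mu)}{2\pi(\lambda+2\mu)}=\frac{V''(1)}{4\sqrt3\,\pi}.
\]
In the notation of \cite{CDM}, $\kappa=\frac1{8\pi}\frac{E}{1-\nu^2}$.

Let $\Omega$ be a smooth, bounded, simply connected domain. After scaling we may assume $\Omega\subset B_{1/2}$. Let $g$ be a smooth map from a neighbourhood of $\R^2\setminus\Omega$ to $\R^2/\Lambda$, with bounded derivatives and with increment $b\in\Lambda$ along $\partial\Omega$. For large $R$ let
\[
X_R^0\coloneqq\{x: x+g(x/R)=0\text{ in }\R^2/\Lambda\}.
\]
The particles of $X^0_R\setminus R\Omega$ are called \emph{frozen}. Let $\Omega_R$ be the $5$-neighbourhood of $R\Omega$. The \emph{clamped problem} is
\begin{equation}\label{e:clamped}
\E_{\min}(R)\coloneqq\min\{\E(X;\Omega_R): X\text{ contains all frozen particles}\}.
\end{equation}
The hard core confines all other particles to $(R\Omega)^+$. So the energy outside $\Omega_R$ does not depend on $X$, and the minimum is attained by compactness.

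Let $M\coloneqq\|b\|$. An \emph{admissible system} $z$ consists of distinct points $z^1,\dots,z^M\in\Omega$ and unit vectors $b^1,\dots,b^M\in\Lambda$ with sum $b$. Let
\[
u^z\coloneqq\sum_{j=1}^Mu_{b^j}(\cdot-z^j)+w,
\]
where $w\in C^\infty(\overline\Omega;\R^2)$ solves $\operatorname{div}\C\nabla w=0$, with boundary values such that $u^z=g$ on $\partial\Omega$. The \emph{renormalized energy} is
\[
\W(z)\coloneqq\lim_{\rho\to0}\bigg(\int_{\Omega\setminus\bigcup_jB_\rho(z^j)}Q(\nabla u^z)\ud x-M\kappa\log\frac1\rho\bigg).
\]
The cross terms in the integrand are integrable. Hence the limit exists, locally uniformly in $z$, and $\W$ is continuous.

\section{Crystalline annuli}\label{s:annuli}

\subsection{Lower bounds}
The rigidity estimate of \cite[Theorem~3.1]{FJM} states the following. If $U$ is a bounded connected Lipschitz domain and $\psi\in H^1(U;\R^2)$, then there is $P\in SO(2)$ with
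\[
\int_U|\nabla\psi-P|^2\ud x\le C(U)\int_U\operatorname{dist}^2(\nabla\psi,SO(2))\ud x,
\]
and $C(U)$ is invariant under dilations.

\begin{lemma}\label{l:rigid}
Let $A_t$ be crystalline. If its holonomy is not a translation, then $\I(A_t)\ge ct^2$. Otherwise there is a rotation $P_t$ with $\int_{A_t}|\nabla\psi-P_t|^2\ud x\le C\,\I(A_t)$.

If $A_{r,r'}$ is crystalline, its holonomy is a translation, and $\I(A_t)\le m$ for $r\le t\le r'/2$, then $|P_t-P_{t'}|\le C\sqrt m/t$ for $r\le t\le t'\le r'/2$.
\end{lemma}

\begin{proof}
Apply the rigidity estimate on a chain of overlapping sectors going once around $A_t$. Consecutive rotations differ by at most $C\,\I(A_t)^{1/2}/t$. After a full turn the rotation is multiplied by $\zeta$. This proves the first two assertions. For the last, compare the rotations of overlapping annuli and sum a geometric series.
\end{proof}

The first two assertions hold equally on annuli of any other fixed ratio. The next bound has an error independent of the ratio, and it needs no a priori bound on the energy.

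\begin{lemma}\label{l:lower}
Let $A\coloneqq A_{r,r'}$ be crystalline, with $r'\ge2r$ and Burgers vector $b$, and let $P\coloneqq P_{r'/2}$. Then
\[
\I(A)\ge|b|^2\Big(\kappa\log\frac{r'}r-C\Big)+c\int_A|\epsilon(x)-\epsilon_b(Px)|^2\ud x .
\]
\end{lemma}

\begin{proof}
Rotate $X$ so that $P=I$. Put $H\coloneqq\nabla\psi-I$ and $m\coloneqq\sup_{r\le t\le r'/2}\I(A_t)$. The map $v\coloneqq\psi-\id-u_b$ is single valued. By Lemma~\ref{l:rigid} and the boundedness of $\nabla\psi$,
\[
\int_{A_t}|H|^2\ud x\le C\min\{m,t^2\}.
\]
By \eqref{e:convex} with $S=\epsilon_b$, and by \eqref{e:lin},
\[
\I(A)\ge\kappa|b|^2\log\frac{r'}r+c\int_A|\epsilon-\epsilon_b|^2\ud x+\int_A\sigma_b:\nabla v\ud x-C\int_A\big(|\epsilon_b||H|^2+|\epsilon_b|^3\big)\ud x .
\]
Summing over dyadic $t$ gives
\[
\int_A|\epsilon_b||H|^2\ud x\le C|b|\sum_t\min\{m/t,t\}\le C|b|\sqrt m .
\]
Since $|b|\le Cr$, we also have $\int_A|\epsilon_b|^3\ud x\le C|b|^2$.

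The integral of $\sigma_b:\nabla v$ reduces to two boundary terms. On each circle we may subtract a constant from $v$, because the resultant vanishes. The trace and Poincar\'e inequalities then give
\begin{equation}\label{e:trace}
\Big|\int_A\sigma_b:\nabla v\ud x\Big|\le C|b|\big(\|\nabla v\|_{L^2(A_r)}+\|\nabla v\|_{L^2(A_{r'/2})}\big).
\end{equation}
This is at most $C|b|(\sqrt m+|b|)$. Finally, $m\le C\int_A|\epsilon-\epsilon_b|^2\ud x+C|b|^2$, and Young's inequality absorbs the terms $C|b|\sqrt m$.
\end{proof}

\subsection{Construction of competitors}
Fix a small $\eta_1>0$, depending only on $V$. We may assume that $\sqrt\eta$ is much smaller than $\eta_1$. Let $\psi$ be a map with values in $\R^2/\Lambda$ that is locally Lipschitz outside a finite set. Call a point $y$ \emph{good} if $|\nabla\psi-P|\le\eta_1$ a.e.\ in $B_3(y)$ for some rotation $P$. Let $X[\psi]$ be the set of good points at which $\psi$ vanishes.

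Near a good point, a lift of $\psi$ is a small Lipschitz perturbation of a rigid motion. So the points of $X[\psi]$ have mutual distances at least $(1+\eta_1)^{-1}$, and they form a configuration with $e\le C$. If $|\nabla\psi-P|\le\omega\le\eta_1$ in $B_6(y)$, then a particle $y$ has six neighbours at distance $1+O(\omega)$. Thus, for every particle $y$ and every rotation $P$,
\begin{equation}\label{e:crude}
e(y)\le C\min\Big\{1,\ \|\nabla\psi-P\|^2_{L^\infty(B_6(y))}\Big\}.
\end{equation}
If $\psi$ is the developing map of $X$, then $X[\psi]=X$ away from the boundary of the crystalline region.

If $\psi$ is of class $C^2$ on $B_6(y)$, with $|\nabla\psi-I|\le\omega\le\eta_1$ and $|\nabla^2\psi|\le\omega'\le\omega$ there, then the bonds at $y$ are $\pm\nabla\psi(y)^{-1}a_i+O(\omega')$. Hence
\begin{equation}\label{e:smooth}
e(y)=\frac{\sqrt3}2\,Q(\nabla\psi(y)-I)+O(\omega^3+\omega\omega').
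\end{equation}
The area per particle is $\frac{\sqrt3}2(1+O(\omega))$. Where $X[\psi]$ is crystalline, its developing map is the piecewise affine interpolation of $\psi$.

\begin{lemma}\label{l:upper}
Let $z$ be an admissible system. Let $\psi(x)\coloneqq x+u^z(x/R)$ in $R\Omega$, and $\psi(x)\coloneqq x+g(x/R)$ elsewhere. For large $R$, $X[\psi]$ contains the frozen particles, and for fixed large $L$
\[
\E\Big(X[\psi];\Omega_R\setminus\bigcup_jB_L(Rz^j)\Big)=M\kappa\log\frac RL+\W(z)+O(1/L)+o(1)
\]
as $R\to\infty$. Moreover, $\E(X[\psi];B_{4R})\le M\kappa\log R+C$. The constants may depend on $z$.
\end{lemma}

\begin{proof}
Let $d$ be the distance to the points $Rz^j$, or $d\coloneqq R$ if $M=0$. In $R\Omega$ we can use \eqref{e:smooth} with $\omega=C/d$ and $\omega'=C/d^2$. The errors, including those from replacing the sum by an integral, add up to $O(1/L)$. By \eqref{e:crude}, the layers along the circles and along $\partial(R\Omega)$ contribute $O(1/L)$ and $O(1/R)$. Also by \eqref{e:crude}, the balls $B_L(Rz^j)$ and the set $B_{4R}\setminus R\Omega$ have energy bounded independently of $R$.
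\end{proof}

\begin{lemma}[Gluing]\label{l:glue}
Let $Z\coloneqq A_{s,s+w}$ with $C\le w\le s$. Let $X_1,X_2$ be crystalline in $Z$, with developing maps $\psi_1,\psi_2$ that have the same Burgers vector. Then there is a configuration $X$, equal to $X_1$ in $B_{s+w/4}$ and to $X_2$ outside $B_{s+3w/4}$, such that for every rotation $P$
\[
\E(X;Z)\le C\int_Z\Big(|\nabla\psi_1-P|^2+|\nabla\psi_2-P|^2+\frac{|\psi_1-\psi_2|^2}{w^2}\Big)\ud x+\E(X_1;Z)+\E(X_2;Z).
\]
If $F\subset X_1\cap X_2$ and $\psi_1=\psi_2$ on $F\cap Z$, we may also require $F\subset X$.
\end{lemma}

\begin{proof}
The difference $\psi_1-\psi_2$ is single valued. Let $\chi$ be a radial cut-off that decreases from $1$ to $0$ in the middle third of $Z$, with $|\nabla\chi|\le C/w$. Put $\psi\coloneqq\psi_2+\chi(\psi_1-\psi_2)$. We take $X[\psi]$ in the middle half of $Z$, $X_1$ inside it, and $X_2$ outside it.

Near $\partial Z$ the energies are those of $X_1$ or $X_2$. Elsewhere we use \eqref{e:crude} together with
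\[
|\nabla\psi-P|\le|\nabla\psi_1-P|+|\nabla\psi_2-P|+C|\psi_1-\psi_2|/w .
\]
The maps $\psi_i$ are affine on cells of unit size. So the squared supremum of the right-hand side on $B_6(y)$ is bounded by $C$ times the integral over $B_8(y)$ of the integrand in the statement. We sum over $y$.

A point of $F\cap Z$ is a zero of $\psi$, so it is missing only if it is not good. In that case we add it, and delete the particles not in $F$ that are closer to it than $(1+\eta_1)^{-1}$. This changes the energy by a bounded amount near points that are not good. The integral of the integrand over a ball of fixed radius around such a point is at least $c$, so the estimate persists.
\end{proof}

\section{The defects of a minimizer}\label{s:defects}

In this section $X$ is either a ground state or a minimizer of \eqref{e:clamped} with $R$ large.

\subsection{The energy of a single defect}

\begin{lemma}[Hole filling]\label{l:hole}
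There are $t_0,c_0,C>0$ with the following property. Let $x$ be a defect and $t\ge t_0$. In the clamped case assume that $t\le c_0R$ and $t\notin[d/4,100d]$, where $d\coloneqq\operatorname{dist}(x,\R^2\setminus R\Omega)$. Suppose that $A_t(x)$ is at distance more than $5$ from all defects, and that its holonomy is trivial if it is crystalline. Then
\[
\E(X;B_t(x))\le C\,\E(X;A_t(x)).
\]
\end{lemma}

\begin{proof}
Let $Z\coloneqq A_{5t/4,7t/4}(x)$, so that $\I(Z)\le\E(X;A_t(x))$ if $A_t(x)$ is crystalline.

Suppose first that $X$ is a ground state or that $t<d/4$. The annulus $A_t(x)$ contains particles, since otherwise removing everything it encloses would lower the energy. So it is crystalline. By Lemma~\ref{l:rigid} and the Poincar\'e inequality, there is a rigid motion $\psi_1$ with
\[
\int_Z\big(|\nabla\psi-\nabla\psi_1|^2+t^{-2}|\psi-\psi_1|^2\big)\ud x\le C\,\E(X;A_t(x)).
\]
Glue the perfect lattice $\psi_1^{-1}(\Lambda)$ inside $Z$ to $X$ outside $Z$. The lattice has zero energy, so minimality gives the claim.

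Now let $100d<t\le c_0R$. For small $c_0$, the curve $\partial(R\Omega)\cap B_{2t}(x)$ stays within distance $t/50$ of a line through $x$. The cells with three frozen vertices fill about half of $Z$. They are connected through their edges within $A_t(x)$, and each frozen particle of $Z$ is a vertex of one of them.

Let $\psi_1$ be the developing map of $X^0_R$ on $B_{2t}(x)$, so that $|\nabla\psi_1-I|\le C/R$. We can normalize $\psi$ so that $\psi=\psi_1$ on these cells. Rigidity and the Poincar\'e inequality now give
\[
\int_Z\big(|\nabla\psi-I|^2+t^{-2}|\psi-\psi_1|^2\big)\ud x\le C\,\E(X;A_t(x))+Ct^2/R^2 .
\]
Glue $X_R^0$ inside $Z$ to $X$ outside $Z$, keeping the frozen particles. Minimality yields
\[
\E(X;B_t(x))\le C\,\E(X;A_t(x))+Ct^2/R^2 .
\]
The left-hand side is at least $\eta$, so the last term can be absorbed if $c_0$ is small.
\end{proof}

\begin{proposition}\label{p:growth}
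For every $\delta>0$ there is $C_\delta$ such that every defect $x$ satisfies
\[
\E(X;B_t(x))\ge(\kappa-\delta)\log t-C_\delta
\]
for all $t\ge1$ if $X$ is a ground state, and for $1\le t\le c_0R$ in the clamped case.
\end{proposition}

\begin{proof}
Let $h(t)$ be the infimum of $\E(X;B_t(x))$ over all defects $x$. Then $h$ is nondecreasing and $h\ge\eta$. Let $K$ be large and $t\ge t_0\ge10$, with $(K+1)t\le c_0R$ in the clamped case. We claim that
\begin{equation}\label{e:rec}
h((K+1)t)\ge h(t)+\min\{h(t),\ \kappa\log K-C\},
\end{equation}
with $C$ independent of $K$. Fix a defect $x$ and let $A\coloneqq A_{3t,(K-1)t}(x)$. There are three cases.

(a) There is a defect $y$ with $2t\le|y-x|\le Kt$. Then $B_t(x)$ and $B_t(y)$ are disjoint subsets of $B_{(K+1)t}(x)$, whose energy is therefore at least $2h(t)$.

(b) There is no such defect, and $A$ is crystalline with nontrivial holonomy. Then $\I(A)\ge\kappa\log K-C$. This follows from Lemma~\ref{l:lower} if the holonomy is a translation, and from Lemma~\ref{l:rigid} otherwise. By \eqref{e:EI}, this amount is added to the energy of $B_t(x)$.

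(c) In the remaining case, Lemma~\ref{l:hole} applies to all but boundedly many of the dyadic annuli $A_s(x)\subset A$. Each application gives $\E(X;B_{2s}(x))\ge(1+1/C)\,\E(X;B_s(x))$. For large $K$, the energy of $B_{(K+1)t}(x)$ is thus at least $2h(t)$.

This proves \eqref{e:rec}. Choose $K$ with $\kappa\log K-C\ge(\kappa-\delta)\log(K+1)$, and iterate from $t_0$. After a number of steps that depends only on $K$ and $\eta$, the minimum in \eqref{e:rec} is attained by its second term. The conclusion follows.
\end{proof}

\subsection{Number, size and separation of the cores}

\begin{proposition}\label{p:structure}
Let $b\in\Lambda$, $M\coloneqq\|b\|$, and $C_0>0$. There are $\rho,C>0$, depending also on $b$ and $C_0$, such that the following holds for large $R$. Let $X$ be a ground state, or a minimizer of \eqref{e:clamped} for this $R$. Suppose that $A_{R,4R}$ is crystalline with Burgers vector $b$, and that
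\begin{equation}\label{e:hyp}
\E(X;B_{4R})\le M\kappa\log R+C_0 .
\end{equation}
Then there are defects $x^1,\dots,x^M\in B_R$ with the following properties.
\begin{itemize}
\item[(i)] Their mutual distances are at least $4R/\rho$, and every defect in $B_{4R}$ is within distance $\rho/2$ of one of them.
\item[(ii)] The annuli $A^j\coloneqq A_{\rho,R/\rho}(x^j)$ are crystalline, with unit Burgers vectors $b^j$ whose sum is $b$. If $P^j$ is the rotation given by Lemma~\ref{l:lower}, then
\[
\int_{A^j}\big|\epsilon(x)-\epsilon_{b^j}(P^j(x-x^j))\big|^2\ud x\le C .
\]
\item[(iii)] The energy in $B_{4R}\setminus\bigcup_jA_{2\rho,R/(2\rho)}(x^j)$ is at most $C$.
\end{itemize}
\end{proposition}

\begin{proof}
Put $s\coloneqq\frac1{100(M+1)}$ and $\delta\coloneqq\frac\kappa{4(M+1)}$. We may assume $c_0\le1/4$.

\emph{Step 1: clusters.} Let $y_1,\dots,y_N$ be a maximal set of defects in $B_R$ with mutual distances at least $2R^s$. Proposition~\ref{p:growth}, applied in the balls $B_{R^s}(y_i)$, and \eqref{e:hyp} give $N\le4(M+1)/s$.

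Call $t\in[8R^s,c_0R]$ \emph{clean} if no distance $|y_i-y_k|$ lies in $[t/4,4t]$. For clean $t$, the relation $|y_i-y_k|<t/4$ is an equivalence. Choose a point $y_\alpha$ in each class $\alpha$. The balls $B_{2t}(y_\alpha)$ are disjoint, and every defect in $B_{4R}$ lies within distance $t/2$ of some $y_\alpha$. The set $B_{4R}\setminus\bigcup_\alpha\overline B_t(y_\alpha)$ is connected and meets $A_{R,4R}$, so it is crystalline.

The holonomy of $A_t(y_\alpha)$ is a translation by some $b_\alpha(t)$. Otherwise its energy would be at least $cR^{2s}$, contradicting \eqref{e:hyp}. With a common developing map we have $\sum_\alpha b_\alpha(t)=b$. By \eqref{e:norm},
\[
\Theta(t)\coloneqq\sum_\alpha|b_\alpha(t)|^2\ge\sum_\alpha\|b_\alpha(t)\|\ge M .
\]

The clean scales form boundedly many intervals $(t',t'')$, and consecutive intervals are separated by a factor of at least $16$. On each interval the classes are constant. The sets $A_{t',t''}(y_\alpha)^+$, for all intervals and all classes, are pairwise disjoint. From the upper end of each interval we remove a piece of logarithmic length $\log2+C/\kappa$, with $C$ as in Lemma~\ref{l:lower}. Let $J$ be the remaining set of scales. Its complement in $[8R^s,c_0R]$ has bounded measure for $\mathrm dt/t$. By Lemma~\ref{l:lower} and \eqref{e:EI}, for every $t_1\in J$,
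\begin{equation}\label{e:balls}
\E(X;B_{4R})\ge\sum_\alpha\E\big(X;B_{t_1-2}(y_\alpha)\big)+\kappa\int_{J\cap[t_1,\infty)}\Theta(t)\,\frac{\mathrm dt}t ,
\end{equation}
where the sum runs over the classes at scale $t_1$.

\emph{Step 2: there are $M$ clusters.} Letting $t_1$ decrease to $\inf J$ in \eqref{e:balls} and using \eqref{e:hyp}, we get
\[
\int_J(\Theta-M)\,\frac{\mathrm dt}t\le Ms\log R+C\le\frac{\log R}{100}+C .
\]
Since $\Theta$ is integer valued, there is $t_1\in J\cap[R^{1/20},R^{1/10}]$ with $\Theta(t_1)=M$. At this scale exactly $M$ classes have a unit Burgers vector, and any other class has Burgers vector zero. Let $k\ge M$ be the number of classes. By \eqref{e:balls} and Proposition~\ref{p:growth},
\[
k(\kappa-\delta)\log t_1+M\kappa\log\frac R{t_1}\le M\kappa\log R+C .
\]
Since $(M+1)(\kappa-\delta)>M\kappa$, this forces $k=M$ for large $R$. Denote the chosen points of these classes by $x^1,\dots,x^M$, and their Burgers vectors by $b^1,\dots,b^M$.

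\emph{Step 3: the clusters are small and far apart.} Let $d_j$ be the largest distance from $x^j$ to a defect in $B_{t_1}(x^j)$, or $10$ if that is larger. Then $d_j\le t_1/2$. If $d_j>10$, we apply Proposition~\ref{p:growth} in the two balls of radius $d_j/2$ centred at $x^j$ and at the farthest defect. In either case,
\[
\E(X;B_{3d_j/2}(x^j))\ge2(\kappa-\delta)\log d_j-C .
\]
By Lemma~\ref{l:lower}, the annulus $A_{2d_j,t_1-4}(x^j)$ adds at least $\kappa\log(t_1/d_j)-C$. This is trivially true if its ratio is less than $2$. Hence
\[
\E(X;B_{t_1-2}(x^j))\ge\kappa\log t_1+\frac\kappa2\log d_j-C .
\]
Inserting this in \eqref{e:balls} and using \eqref{e:hyp}, we obtain
\[
\frac12\sum_j\log d_j+\int_{J\cap[t_1,\infty)}(\Theta-M)\,\frac{\mathrm dt}t\le C .
\]
So the $d_j$ are bounded.

The $M$ unit vectors $b^j$ have a sum of norm $M$, so any $l$ of them have a sum of norm $l$. For $t\in J$ with $t>|x^i-x^j|$ and $i\ne j$, the points $x^i$ and $x^j$ belong to the same class. Then \eqref{e:norm} gives $\Theta(t)\ge M+1$. It follows that $\log(R/|x^i-x^j|)\le C$, and (i) holds for a suitable $\rho$.

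Finally, we apply Lemma~\ref{l:lower} in the annuli $A^j$, and then in the annuli $A_{3\rho,R/(3\rho)}(x^j)$. Each time the main terms add up to $M\kappa\log R-C$. Comparison with \eqref{e:hyp} gives (ii) and (iii).
\end{proof}

\section{Classification of ground states}\label{s:ground}

\begin{definition}
A configuration is an \emph{edge dislocation} if, after a rigid motion, it is crystalline outside a ball and has a developing map of the form \eqref{e:far} there, with $v$ single valued.
\end{definition}

\begin{theorem}\label{t:class}
For a nonempty ground state $X$ the following are equivalent:
\begin{itemize}
\item[(a)] $X$ has finitely many defects;
\item[(b)] $\liminf_{r\to\infty}\E(X;B_r)/\log r<\infty$;
\item[(c)] $X$ is a rigid copy of $\Lambda$ or an edge dislocation.
\end{itemize}
Moreover, there are $\gamma\in\R$ and $\rho_*>0$, depending only on $V$, with the following property. If a ground state $X$ is an edge dislocation, then its defects lie in a ball of radius $\rho_*$, and
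\[
\E(X;B_r)=\kappa\log r+\gamma+o(1)\qquad\text{as }r\to\infty .
\]
\end{theorem}

We prove the theorem after three lemmas. We use that Korn's inequality $\|\nabla v-S\|_{L^2}\le C\|\sym\nabla v\|_{L^2}$, with $S$ a suitable constant skew matrix, holds on all annuli $A_{r,r'}$ with $r'\ge2r$, with the same constant. Indeed, Korn's inequality on $A_r$ lets us extend $v$ to the hole, and we can then apply it on $B_{r'}$.

\begin{lemma}\label{l:core}
For every edge dislocation $X$, the limit
\[
\gamma(X)\coloneqq\lim_{r\to\infty}\big(\E(X;B_r)-\kappa\log r\big)
\]
exists, and it is invariant under rigid motions.
\end{lemma}

\begin{proof}
Since $\nabla v\in L^2$ and $\nabla\psi$ is constant on cells, $\nabla v\to0$ at infinity. We have
\[
W(\nabla\psi)=Q(\beta_b)+\sigma_b:\nabla v+O(|\nabla v|^2+|\beta_b|^3).
\]
By \eqref{e:trace}, $\I(A_{r,r'})-\kappa\log(r'/r)\to0$ as $r\to\infty$, uniformly in $r'\ge2r$. The energy in a layer of bounded width along $\partial B_r$ also tends to zero. With \eqref{e:EI}, this gives both assertions.
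\end{proof}

\begin{lemma}[Exchange of cores]\label{l:exchange}
Let $X_1$ be a ground state that is an edge dislocation, and let $b\in\Lambda$ be a unit vector. Let $0<\delta<1/2$, and let $X_2$ be crystalline in $A_{L/2,2L}$, with Burgers vector $b$ and
\[
\int_{A_{L/2,2L}}|\nabla\psi_2-I-\beta_b|^2\ud x\le\tau .
\]
If $L$ is large, there is a configuration $X$, equal to $X_2$ outside $B_{(1+3\delta/4)L}$, with
\[
\E(X;B_{(1+\delta)L})\le\kappa\log L+\gamma(X_1)+C\delta+C\delta^{-2}(\tau+\omega_L).
\]
Here $\omega_L$ depends only on $X_1$ and $L$, and $\omega_L\to0$ as $L\to\infty$.
\end{lemma}

\begin{proof}
By isotropy, after rotating $X_1$ we may assume that its developing map $\psi_1$ has the form \eqref{e:far} with the given $b$. Translating $X_1$ by a vector $h$ with $|h|\le1$ changes the mean of $\psi_1-\psi_2$ on $A_L$ by $-h+O(1/L)$. We may also add a lattice vector to $\psi_1$. So we can arrange that this mean is $O(1/L)$. The Poincar\'e inequality then gives
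\[
\int_{A_L}|\psi_1-\psi_2|^2\ud x\le CL^2(\tau+\omega_L).
\]
Apply Lemma~\ref{l:glue} in $Z\coloneqq A_{L,(1+\delta)L}$ with $P=I$. Since $\int_{Z^+}|\beta_b|^2\ud x\le C\delta$, the claim follows from Lemma~\ref{l:core}.
\end{proof}

\begin{lemma}\label{l:finite}
A ground state with finitely many defects satisfies condition \textup{(b)}.
\end{lemma}

\begin{proof}
Put $F(r)\coloneqq\E(X;B_r)$, and suppose that $F(r)/\log r\to\infty$. Then $X$ is infinite, hence crystalline outside a ball. Removing all particles from $B_r$ shows that $F(r)\le Cr$. By Lemma~\ref{l:rigid}, the holonomy is therefore a translation by some $b$.

Since $F(r)/r^{3/2}\to0$, we can choose $t_n\to\infty$ such that $m_n\coloneqq F(t_n)$ satisfies
\[
F(Kt_n)\le2K^{3/2}m_n\qquad\text{for all }K\ge1 .
\]
Note that $\log t_n=o(m_n)$ and $\sqrt{m_n}=o(t_n)$. For each $n$, rotate $X$ so that $P_{t_n}=I$. By Lemma~\ref{l:rigid}, after subtracting constants, the maps
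\[
v_n(x)\coloneqq m_n^{-1/2}(\psi-\id-u_b)(t_nx)
\]
are bounded in $H^1_{\mathrm{loc}}(\R^2\setminus\{0\})$. We may assume that they converge weakly to some $v$.

Use \eqref{e:convex} with $S=\sqrt{m_n}\,t_n^{-1}S_0(\cdot/t_n)$, where $S_0$ is smooth, symmetric, and compactly supported in $B_K\setminus\{0\}$. By \eqref{e:lin}, the nonlinear errors are $O(m_n^{3/2}/t_n)=o(m_n)$. Taking the supremum over $S_0$, we get for $K\ge1$
\begin{equation}\label{e:lsc}
\int_{B_K}Q(\nabla v)\ud x\le\liminf_{n\to\infty}\frac{F(Kt_n)}{m_n}\le2K^{3/2}.
\end{equation}
By Korn's inequality, $v\in H^1_{\mathrm{loc}}(\R^2)$.

Write $b$ as a sum of unit vectors $b^j$, and fix distinct points $z^j\in B_{1/2}$. For smooth $\varphi$ and a constant $c_n$, let $X_n$ be the configuration $X[\psi_n]$, where
\[
\psi_n(x)\coloneqq x+\sum_ju_{b^j}(x-t_nz^j)+\sqrt{m_n}\,\varphi(x/t_n)+c_n .
\]
Let $1\le K<K'\le2K$. By \eqref{e:crude} and \eqref{e:smooth}, $\E(X_n;B_{K't_n})/m_n\to\int_{B_{K'}}Q(\nabla\varphi)\ud x$.

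Divide $A_{Kt_n,K't_n}$ into $k$ annuli of equal width. One of them, $Z$, satisfies
\[
\int_Z|\nabla\psi-I|^2\ud x+\E(X;Z)\le C_Km_n/k .
\]
Choose $c_n$ to match the constant subtracted from $v_n$, and glue $X_n$ inside $Z$ to $X$ outside $Z$. Minimality and Rellich's theorem give
\[
\limsup_{n\to\infty}\frac{F(Kt_n)}{m_n}\le\int_{B_{K'}}Q(\nabla\varphi)\ud x+\frac{C_K}k+C\int_{A_{K,K'}}\Big(|\nabla\varphi|^2+\frac{k^2|\varphi-v|^2}{(K'-K)^2}\Big)\ud x .
\]
By density this holds for all $\varphi\in H^1_{\mathrm{loc}}(\R^2)$. If $\varphi=v$ outside $B_K$, we let $k\to\infty$ and then $K'\to K$, and obtain
\begin{equation}\label{e:usc}
\limsup_{n\to\infty}\frac{F(Kt_n)}{m_n}\le\int_{B_K}Q(\nabla\varphi)\ud x .
\end{equation}
By \eqref{e:lsc} and \eqref{e:usc}, $v$ minimizes the linear energy locally. So $\operatorname{div}\C\nabla v=0$ in $\R^2$. Interior estimates and \eqref{e:lsc} give $|\sym\nabla v(x)|^2\le CK^{-1/2}$ for all large $K$, and hence $\sym\nabla v=0$. Now \eqref{e:usc} with $K=1$ and $\varphi=v$ reads $1\le0$, a contradiction.
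\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:class}]
Clearly (c) implies (a), and (a) implies (b) by Lemma~\ref{l:finite}. Assume (b), so that $\E(X;B_r)\le m\log r$ for some $m$ and for a sequence of radii $r\to\infty$. In Steps 1--3 the constants may depend on $m$.

\emph{Step 1: a long crystalline annulus.} Consider the closed dyadic annuli between the radii $\sqrt r$ and $r/2$. By Proposition~\ref{p:growth}, a defect in one of them has energy at least $\frac\kappa4\log r$ in the ball of radius $\sqrt r$ around it. For annuli that are not adjacent, these balls are disjoint. So only boundedly many of the annuli contain a defect. Hence there is an annulus $A\coloneqq A_{r',r''}\subset B_{r/2}$, at distance more than $5$ from all defects, with $r'\ge\sqrt r$ and $r''/r'\ge r^c$.

For large $r$ the ball $B_{r'}$ contains particles. If $A$ contained none, they would form an isolated finite cluster. Such a cluster has positive energy, since an extreme particle has fewer than six neighbours, and it could be removed. So $A$ is crystalline. By Lemmas~\ref{l:rigid} and~\ref{l:lower}, its holonomy is a translation by a bounded vector $b$. We may assume that $b$ does not depend on $r$. Put $M\coloneqq\|b\|$.

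\emph{Step 2: at most one core.} By the pigeonhole principle there is $R\in[\sqrt{r'r''},r''/8]$ with $\E(X;A_{4R})\le C$. Fix distinct points $z^j\in B_{1/2}$ and unit vectors $b^1,\dots,b^M$ with sum $b$. As in Lemma~\ref{l:upper}, the map $x+\sum_ju_{b^j}(x-Rz^j)+\mathrm{const}$ generates a configuration with energy at most $M\kappa\log R+C$ in $B_{8R}$.

Rotate this configuration according to Lemma~\ref{l:rigid}, and choose the constant so that the developing maps have the same mean on $A_{5R,7R}$. Gluing it to $X$ in that annulus costs a bounded energy. By minimality, \eqref{e:hyp} holds with $C_0$ independent of $r$, so Proposition~\ref{p:structure} applies. The defects $x^j$ lie in $B_{r'}$, and $R/r'\to\infty$. Hence (i) forces $M\le1$.

If $M=0$, letting $r\to\infty$ shows that $X$ has no defects and has finite total energy. Then $\E(X;A_t)\to0$. Gluing a perfect lattice into $B_t$, as in Lemma~\ref{l:hole}, gives $\E(X;B_t)\le C\,\E(X;A_t)\to0$. So the strain vanishes everywhere, and $X$ is a rigid copy of $\Lambda$.

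\emph{Step 3: the far field.} Let $M=1$. By (i), all defects of $X$ lie in a fixed ball. Along a subsequence $x^1$ is fixed, and we take it as the origin. By (ii), $\I(A_t)\le C$ for all $t\ge\rho$. By Lemma~\ref{l:rigid}, $P_t$ converges at the rate $1/t$, and we rotate $X$ so that the limit is $I$. With $H\coloneqq\nabla\psi-I$, Lemma~\ref{l:rigid}, (ii) and Fatou's lemma give
\begin{equation}\label{e:H}
\sup_{t\ge\rho}\int_{A_t}|H|^2\ud x<\infty,\qquad\int_{\R^2\setminus B_\rho}|\epsilon-\epsilon_b|^2\ud x<\infty .
\end{equation}
By the second bound, $\epsilon\to0$ at infinity. So the oscillation of $H$ on balls of fixed radius $L$ tends to zero. By the first bound, each such ball far from the origin contains a point with $|H|\le C/L$. As $L$ is arbitrary, $H\to0$ at infinity.

Let $v\coloneqq\psi-\id-u_b$. By \eqref{e:lin},
\[
|\sym\nabla v|\le|\epsilon-\epsilon_b|+2|\beta_b|^2+2|\nabla v|^2 .
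\]
Apply Korn's inequality on $A_{t,T}$, where $T\ge2t$. The skew matrix is controlled on the outermost dyadic annulus by \eqref{e:H}. We obtain
\[
\|\nabla v\|_{L^2(A_{t,T})}\le C+C\|\nabla v\|_{L^\infty(\R^2\setminus B_t)}\|\nabla v\|_{L^2(A_{t,T})}.
\]
For large $t$ the last term can be absorbed. Letting $T\to\infty$ gives $\nabla v\in L^2$. So $X$ is an edge dislocation, and (c) holds.

\emph{Step 4: the core energy.} Let $X,X'$ be ground states that are edge dislocations, with $X$ in the position \eqref{e:far}. Apply Lemma~\ref{l:exchange} with $X_1=X'$ and $X_2=X$, and use the minimality of $X$. Letting $L\to\infty$ and then $\delta\to0$ gives $\gamma(X)\le\gamma(X')$. By symmetry the two values agree, and we call the common value $\gamma$. Then \eqref{e:hyp} holds for large $R$, with $M=1$ and with $C_0$ depending only on $V$. Proposition~\ref{p:structure} gives $\rho_*$.
\end{proof}

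\section{Existence and finite systems of dislocations}\label{s:finite}

\begin{theorem}\label{t:exist}
For every potential satisfying \textup{(V1)} and \textup{(V2)} there is a ground state that is an edge dislocation.
\end{theorem}

\begin{theorem}\label{t:clamped}
Let $\Omega$, $g$, $b$ and $M=\|b\|$ be as in \eqref{e:clamped}. Then $\W$ attains its minimum among admissible systems, and
\[
\E_{\min}(R)=M(\kappa\log R+\gamma)+\min\W+o(1)\qquad\text{as }R\to\infty .
\]
For large $R$, the defects of any minimizer $X_R$ lie in $M$ balls $B_\rho(x_R^j)$, with $\rho$ independent of $R$. The Burgers vectors $b^j$ around these balls have unit length.

Every sequence $R\to\infty$ has a subsequence along which the systems $(x^j_R/R,b^j)_j$ converge to a minimizer of $\W$, and each $X_R-x_R^j$ converges locally to a ground state that is an edge dislocation.
\end{theorem}

\begin{proof}[Proof of Theorems~\ref{t:exist} and~\ref{t:clamped}]
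\emph{Step 1: position of the cores.} By Lemma~\ref{l:upper}, $X_R$ satisfies \eqref{e:hyp}. Proposition~\ref{p:structure} provides $x_R^j$ and $b^j$.

Let $d$ be the distance from $x_R^j$ to $\R^2\setminus R\Omega$. For $100d+C\le t\le cR$, the annulus $A_t(x^j_R)$ contains a sector of angle $\pi/2$ tiled by cells with frozen vertices. There $|\epsilon|\le C/R$. By analyticity and homogeneity, the integral of $|\epsilon_{b^j}|^2$ over any such sector centred at the origin is bounded below by a positive constant. So, for small $c$, each dyadic $t$ in this range contributes a fixed amount to the integral in (ii). Hence $d\ge cR$. Together with (i), this shows that along a subsequence the $b^j$ are constant and the systems $z_R\coloneqq(x_R^j/R,b^j)_j$ converge to an admissible system $z$.

Normalize the developing map $\psi_R$ so that it agrees with $x+g(x/R)$ at the frozen particles, and put $H\coloneqq\nabla\psi_R-I$. In the frozen region $|H|\le C/R$. We use (ii), (iii) and the rigidity estimate, first on boundedly many overlapping balls of radius comparable to $R$, and then through Lemma~\ref{l:rigid}. This gives
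\begin{equation}\label{e:HR}
\int_{B_R\setminus\bigcup_jB_{R/\rho}(x_R^j)}|H|^2\ud x\le C,\qquad
\int_{A_t(x^j_R)}|H|^2\ud x\le C\quad\text{for }\rho\le t\le R/\rho .
\end{equation}

\emph{Step 2: the limits at the cores.} By the hard core and (iii), along a further subsequence $X_R-x_R^j$ converges locally to a configuration $X^j$. The energies converge on balls whose boundaries contain no particle of $X^j$.

We claim that $X^j$ is a ground state. Let $X'$ differ from $X^j$ in a bounded set. Take a large circle that encloses this set and $B_{2\rho}$, and that contains no particle of $X^j$. Use $X'$ inside the circle and $X_R-x_R^j$ outside it. Near the circle all distances are bounded away from $r_-$. So for large $R$ this gives a competitor for \eqref{e:clamped}, and the energies pass to the limit. The minimality of $X_R$ proves the claim.

By (iii) and \eqref{e:HR}, $\E(X^j;B_r)\le C\log r$ for large $r$. The Burgers vector of $X^j$ is $b^j\ne0$. By Theorem~\ref{t:class}, $X^j$ is an edge dislocation. Taking for $g$ Volterra's displacement with a unit Burgers vector, centred at a point of $\Omega$, we have proved Theorem~\ref{t:exist}.

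The bound \eqref{e:HR} also shows that no rotation is needed to bring $X^j$ into the form \eqref{e:far}. Thus, locally in $L^2$ outside a ball,
\begin{equation}\label{e:local}
\nabla\psi_R(x^j_R+\cdot)\to I+\beta_{b^j}+\nabla v^j,\qquad\nabla v^j\in L^2 .
\end{equation}

\emph{Step 3: lower bound.} Fix a large $L$, and set
\[
G\coloneqq R\Omega\setminus\bigcup_j\overline B_{L+2}(x^j_R),\qquad u_R(x)\coloneqq u^{z_R}(x/R),\qquad v_R\coloneqq\psi_R-\id-u_R .
\]
The map $v_R$ is single valued in $G$. By \eqref{e:convex} with $S=\sym\nabla u_R$, and by \eqref{e:lin},
\[
\I(G)\ge\int_GQ(\nabla u_R)\ud x+\int_G\C\nabla u_R:\nabla v_R\ud x-C\int_G\big(|\nabla u_R||H|^2+|\nabla u_R|^3\big)\ud x .
\]
The first integral equals $M\kappa\log\frac R{L+2}+\W(z)+o(1)$. The last is at most $C/L$, by \eqref{e:HR} and because $|\nabla u_R|$ is at most $C$ divided by the distance to the cores.

The second integral reduces to boundary terms. Every $x\in\partial(R\Omega)$ is within distance $2$ of a frozen particle, so
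\[
|v_R(x)|\le C\|H\|_{L^\infty(B_2(x))}+C/R .
\]
By \eqref{e:HR}, the integral of $|v_R|$ over $\partial(R\Omega)$ is at most $C\sqrt R$. Since $|\nabla u_R|\le C/R$ there, this boundary term tends to zero. As in \eqref{e:trace}, the term on the $j$-th circle is at most $C\|\nabla v_R\|_{L^2(A_{L+2}(x^j_R))}$. By \eqref{e:local}, this converges to $C\|\nabla v^j\|_{L^2(A_{L+2})}$, which tends to zero as $L\to\infty$.

By \eqref{e:EI}, $\E_{\min}(R)\ge\I(G)+\sum_j\E(X_R;B_L(x_R^j))$. Moreover,
\[
\liminf_{R\to\infty}\E(X_R;B_L(x_R^j))\ge\E(X^j;B_L),
\]
and the right-hand side is $\kappa\log L+\gamma+o(1)$ as $L\to\infty$. Letting $R\to\infty$ along the subsequence, and then $L\to\infty$, we obtain
\begin{equation}\label{e:liminf}
\liminf_{R\to\infty}\big(\E_{\min}(R)-M\kappa\log R\big)\ge M\gamma+\W(z).
\end{equation}

\emph{Step 4: upper bound.} Let $z'$ be any admissible system, and take the configuration of Lemma~\ref{l:upper} for $z'$. Around each of its singular points it satisfies the hypothesis of Lemma~\ref{l:exchange} with $\tau\le C(L^{-2}+L^2R^{-2})$. Insert there the ground state of Theorem~\ref{t:exist}. Letting $R\to\infty$, then $L\to\infty$, and then $\delta\to0$, we get
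\[
\limsup_{R\to\infty}\big(\E_{\min}(R)-M\kappa\log R\big)\le M\gamma+\W(z').
\]
Together with \eqref{e:liminf}, this shows that $z$ minimizes $\W$. Every sequence $R\to\infty$ has a subsequence for which \eqref{e:liminf} holds, so the expansion follows.
\end{proof}

\begin{remark}
The cores consist of disclinations, as in \cite{Esh,CDM}. Extend the distant cells of an edge dislocation $X$ to a triangulation of the plane with vertex set $X$, and make every triangle equilateral with side one. A vertex of degree $n$ becomes a wedge disclination with Frank angle $(6-n)\pi/3$. On a large circle $\nabla\psi$ is close to $I$, so by the Gauss--Bonnet formula these angles add up to zero. They do not all vanish, because the corresponding rotations compose to the translation by $b$. Each core is thus a bounded, neutral group of wedge disclinations of both signs.
\end{remark}

\begin{remark}
We do not compute $\gamma$, and we claim neither that the core is unique nor that it is a single pair of vertices of degrees five and seven. The proofs use the short range of $V$, so they do not cover the long-range potentials of \cite{Theil}. Ground states with infinitely many defects, such as grain boundaries, are not classified here.
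\end{remark}

\begin{thebibliography}{99}

\bibitem{ADGP} R. Alicandro, L. De Luca, A. Garroni, M. Ponsiglione, Metastability and dynamics of discrete topological singularities in two dimensions: a $\Gamma$-convergence approach, \emph{Arch. Ration. Mech. Anal.} 214 (2014), 269--330.

\bibitem{ADLPP} R. Alicandro, L. De Luca, G. Lazzaroni, M. Palombaro, M. Ponsiglione, Coarse-graining of a discrete model for edge dislocations in the regular triangular lattice, \emph{J. Nonlinear Sci.} 33 (2023).

\bibitem{ADPP} R. Alicandro, L. De Luca, M. Palombaro, M. Ponsiglione, $\Gamma$-convergence analysis of the nonlinear self-energy induced by edge dislocations in semi-discrete and discrete models in two dimensions, \emph{Adv. Calc. Var.} 18 (2025).

\bibitem{AO} M. P. Ariza, M. Ortiz, Discrete crystal elasticity and discrete dislocations in crystals, \emph{Arch. Ration. Mech. Anal.} 178 (2005), 149--226.

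\bibitem{AFS} Y. Au Yeung, G. Friesecke, B. Schmidt, Minimizing atomic configurations of short range pair potentials in two dimensions: crystallization in the Wulff shape, \emph{Calc. Var. Partial Differential Equations} 44 (2012), 81--100.

\bibitem{BBH} F. Bethuel, H. Brezis, F. H\'elein, \emph{Ginzburg--Landau Vortices}, Birkh\"auser, 1994.

\bibitem{CL} P. Cermelli, G. Leoni, Renormalized energy and forces on dislocations, \emph{SIAM J. Math. Anal.} 37 (2005), 1131--1160.

\bibitem{CDM} P. Cesana, L. De Luca, M. Morandotti, Semidiscrete modeling of systems of wedge disclinations and edge dislocations via the Airy stress function method, \emph{SIAM J. Math. Anal.} 56 (2024), 79--136; arXiv:2207.02511.

\bibitem{DCL} E. De Giorgi, M. Carriero, A. Leaci, Existence theorem for a minimum problem with free discontinuity set, \emph{Arch. Ration. Mech. Anal.} 108 (1989), 195--218.

\bibitem{DF} L. De Luca, G. Friesecke, Crystallization in two dimensions and a discrete Gauss--Bonnet theorem, \emph{J. Nonlinear Sci.} 28 (2018), 69--90.

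\bibitem{DGP} L. De Luca, A. Garroni, M. Ponsiglione, $\Gamma$-convergence analysis of systems of edge dislocations: the self energy regime, \emph{Arch. Ration. Mech. Anal.} 206 (2012), 885--910.

\bibitem{EOS} V. Ehrlacher, C. Ortner, A. V. Shapeev, Analysis of boundary conditions for crystal defect atomistic simulations, \emph{Arch. Ration. Mech. Anal.} 222 (2016), 1217--1268.

\bibitem{Esh} J. D. Eshelby, A simple derivation of the elastic field of an edge dislocation, \emph{Brit. J. Appl. Phys.} 17 (1966), 1131--1135.

\bibitem{FGS} M. Fortuna, A. Garroni, E. Spadaro, On the Read--Shockley energy for grain boundaries in 2D polycrystals, \emph{Comm. Pure Appl. Math.} 78 (2025).

\bibitem{FJM} G. Friesecke, R. D. James, S. M\"uller, A theorem on geometric rigidity and the derivation of nonlinear plate theory from three-dimensional elasticity, \emph{Comm. Pure Appl. Math.} 55 (2002), 1461--1506.

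\bibitem{GLP} A. Garroni, G. Leoni, M. Ponsiglione, Gradient theory for plasticity via homogenization of discrete dislocations, \emph{J. Eur. Math. Soc.} 12 (2010), 1231--1266.

\bibitem{Gin} J. Ginster, Plasticity as the $\Gamma$-limit of a two-dimensional dislocation energy: the critical regime without the assumption of well-separateness, \emph{Arch. Ration. Mech. Anal.} 233 (2019), 1253--1288.

\bibitem{HR} R. C. Heitmann, C. Radin, The ground state for sticky disks, \emph{J. Stat. Phys.} 22 (1980), 281--287.

\bibitem{HL} J. P. Hirth, J. Lothe, \emph{Theory of Dislocations}, 2nd ed., Wiley, 1982.

\bibitem{HO} T. Hudson, C. Ortner, Existence and stability of a screw dislocation under anti-plane deformation, \emph{Arch. Ration. Mech. Anal.} 213 (2014), 887--929.

\bibitem{Jer} R. L. Jerrard, Lower bounds for generalized Ginzburg--Landau functionals, \emph{SIAM J. Math. Anal.} 30 (1999), 721--746.

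\bibitem{LL} G. Lauteri, S. Luckhaus, An energy estimate for dislocation configurations and the emergence of Cosserat-type structures in metal plasticity, arXiv:1608.06155.

\bibitem{LM} S. Luckhaus, L. Mugnai, On a mesoscopic many-body Hamiltonian describing elastic shears and dislocations, \emph{Contin. Mech. Thermodyn.} 22 (2010), 251--290.

\bibitem{MSZ} S. M\"uller, L. Scardia, C. I. Zeppieri, Geometric rigidity for incompatible fields and an application to strain-gradient plasticity, \emph{Indiana Univ. Math. J.} 63 (2014), 1365--1396.

\bibitem{Pon} M. Ponsiglione, Elastic energy stored in a crystal induced by screw dislocations: from discrete to continuous, \emph{SIAM J. Math. Anal.} 39 (2007), 449--469.

\bibitem{Rad} C. Radin, The ground state for soft disks, \emph{J. Stat. Phys.} 26 (1981), 365--373.

\bibitem{San1} E. Sandier, Lower bounds for the energy of unit vector fields and applications, \emph{J. Funct. Anal.} 152 (1998), 379--403.

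\bibitem{San2} E. Sandier, Locally minimising solutions of $-\Delta u=u(1-|u|^2)$ in $\R^2$, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 128 (1998), 349--358.

\bibitem{SZ} L. Scardia, C. I. Zeppieri, Line-tension model for plasticity as the $\Gamma$-limit of a nonlinear dislocation energy, \emph{SIAM J. Math. Anal.} 44 (2012), 2372--2400.

\bibitem{Sha} I. Shafrir, Remarks on solutions of $-\Delta u=(1-|u|^2)u$ in $\R^2$, \emph{C. R. Acad. Sci. Paris S\'er. I} 318 (1994), 327--331.

\bibitem{Theil} F. Theil, A proof of crystallization in two dimensions, \emph{Comm. Math. Phys.} 262 (2006), 209--236.

\bibitem{V07} V. Volterra, Sur l'\'equilibre des corps \'elastiques multiplement connexes, \emph{Ann. Sci. \'Ecole Norm. Sup.} 24 (1907), 401--517.

\bibitem{Wid} K.-O. Widman, H\"older continuity of solutions of elliptic systems, \emph{Manuscripta Math.} 5 (1971), 299--308.

\end{thebibliography}

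\end{document}
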